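\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Hd}{\mathcal H_d}
\newcommand{\Md}{\mathcal M_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Minimal Riesz energy at and above the critical exponent:\\
rectifiable sets, separation, and the second term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$-point configurations of minimal Riesz $s$-energy on a compact $d$-dimensional set, for $s\ge d$. In the critical case $s=d$ we prove the Hardin--Saff energy asymptotics and equidistribution on every $d$-rectifiable set, with no smoothness assumption. On a closed $C^2$ manifold we show that the separation and covering radius of $d$-energy minimizers have the optimal order $N^{-1/d}$. On a convex polytope the separation has the exact order $(N(\log N)^{1-\theta})^{-1/d}$, where $\theta$ is the smallest normalized solid angle. Finally, we find the second term of the minimal energy for $d\le s<d+2/3$ on every smooth closed manifold, for $d\le s<d+4/5$ on the sphere, and for $d\le s<d+1$ on flat closed manifolds.
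\end{abstract}

\section{Introduction}

A standard way to spread $N$ points over a sphere, or over another compact set $A\subset\R^p$, is to let them repel one another. For $s>0$, the {\bf Riesz $s$-energy} of an $N$-point set $\omega_N$ and the {\bf minimal $s$-energy} of $A$ are
\[
E_s(\omega_N):=\sum_{x\ne y\in\omega_N}|x-y|^{-s},\qquad
\En_s(A,N):=\inf_{\omega_N\subset A}E_s(\omega_N),
\]
where the sum is over ordered pairs. A set attaining the infimum is called {\bf optimal} and is denoted by $\omega_N^*$. We are concerned with $d$-dimensional sets $A$ and exponents $s\ge d$. The case $s=d$ is special because all distance scales between $N^{-1/d}$ and $1$ contribute equally to the energy, and less has been known about it.

We first fix notation and recall the earlier results. The {\bf separation} and the {\bf covering radius} of $\omega_N$ are
\[
\delta(\omega_N):=\min_{x\ne y\in\omega_N}|x-y|,\qquad
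\rho(\omega_N,A):=\max_{z\in A}\dist(z,\omega_N).
\]
Hausdorff measure $\Hd$ is normalized to agree with Lebesgue measure on $\R^d$. We write $\sigma:=\Hd|_A$, let $\beta_k$ be the volume of the unit ball of $\R^k$, and put $\beta:=\beta_d$. A set is {\bf $d$-rectifiable} if it is a Lipschitz image of a bounded subset of $\R^d$. It is {\bf $(\Hd,d)$-rectifiable} if it has finite $\Hd$-measure and is covered, up to a null set, by countably many $d$-rectifiable sets. With $A(r)$ the open $r$-neighborhood of $A$, the {\bf Minkowski content} is
\[
\Md(A):=\lim_{r\to0}\frac{\mathcal H_p(A(r))}{\beta_{p-d}\,r^{p-d}}
\]
when the limit exists. Every compact $d$-rectifiable set satisfies $\Md(A)=\Hd(A)$ \cite[3.2.39]{Fed}.

The starting point is the theorem of Hardin and Saff \cite[Theorem 2.4]{HS}, known as the poppy-seed bagel theorem. We state its first part as extended by Borodachov, Hardin and Saff \cite{BHS08}.

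\begin{theorem}\label{known1}
Let $A\subset\R^p$ be compact. If $s>d$ and $A$ is $(\Hd,d)$-rectifiable with $\Md(A)=\Hd(A)$, then
\[
\lim_{N\to\infty}\frac{\En_s(A,N)}{N^{1+s/d}}=\frac{C_{s,d}}{\Hd(A)^{s/d}},
\]
where $0<C_{s,d}<\infty$ is independent of $A$. If $A$ lies in a $d$-dimensional $C^1$ manifold, then
\begin{equation}\label{critical}
\lim_{N\to\infty}\frac{\En_d(A,N)}{N^2\log N}=\frac{\beta}{\Hd(A)} .
\end{equation}
In either case, if $\Hd(A)>0$ and $\omega_N\subset A$ satisfies $E_s(\omega_N)/\En_s(A,N)\to1$, then
\begin{equation}\label{equi}
\frac1N\sum_{x\in\omega_N}\delta_x\longrightarrow\frac{\sigma}{\Hd(A)}
\end{equation}
in the weak-star topology, where $\delta_x$ is the unit mass at $x$.
\end{theorem}

Formula \eqref{critical} is also known for rectifiable Jordan arcs \cite{MMRS} and for strongly rectifiable sets \cite[Section 9.5]{Book}. Roughly, the latter can be split into finitely many almost isometric images of subsets of $\R^d$ and a remainder of lower dimension.

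The critical case also lags behind with regard to separation.

\begin{theorem}[\cite{KS,HS,BHS08}]\label{known2}
If $A$ is compact and $\Hd(A)>0$, then $\delta(\omega_N^*)\ge cN^{-1/d}$ for $s>d$, and $\delta(\omega_N^*)\ge c(N\log N)^{-1/d}$ for $s=d$.
\end{theorem}

On the unit sphere $S^d$ the order $N^{-1/d}$ is known for $d-1\le s<d$ too \cite{KSS}, and hence on both sides of $s=d$. For $s>d$ the matching bound for the covering radius is proved in \cite{HSW}.

As to the next term of the energy, we have the following.

\begin{theorem}[\cite{BrHS,BMO}]\label{known3}
For $d\ge2$, $\ \En_d(S^d,N)=\dfrac{\beta}{\Hd(S^d)}N^2\log N+O(N^2)$.
\end{theorem}

Brauchart, Hardin and Saff \cite[Conjecture 5]{BrHS} conjectured that the remainder is asymptotic to a constant times $N^2$, and proposed the constant $-0.085768\ldots$ for $S^2$. Steinerberger \cite{St} recently constructed points on $S^2$ attaining this value, which gives the upper bound. For $s>d$, analytic continuation suggests a second term $V_s(S^d)N^2$, where $V_s(S^d)$ is the continuation of the energy integral. A lower bound containing this term, but not the sharp leading constant, is given in \cite[Section 3.2]{BrHS}. For smooth closed curves the second term was found by Borodachov \cite{Bor}. For work in the range $s<d$, see \cite{PS,BGHM}.

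These results leave three questions.
\begin{enumerate}
\item[(a)] Do \eqref{critical} and \eqref{equi} hold for $s=d$ on all compact $d$-rectifiable sets?
\item[(b)] Can the logarithm be removed from Theorem~\ref{known2}?
\item[(c)] What is the second term of $\En_s(A,N)$ for $s\ge d\ge2$?
\end{enumerate}
We show that the answer to (a) is yes. The answer to (b) is yes on closed manifolds and no on balls and polytopes, where we find the exact power of the logarithm. We answer (c) on smooth closed manifolds for $s=d$ and for an interval of larger exponents.

\section{Main Results}

Our first theorem covers the case $s=d$ under the same hypothesis as the case $s>d$ of Theorem~\ref{known1}.

\begin{theorem}\label{main1}
Let $A\subset\R^p$ be a compact $(\Hd,d)$-rectifiable set with $\Md(A)=\Hd(A)$; for instance, any compact $d$-rectifiable set. Then \eqref{critical} holds, the limit being $\infty$ when $\Hd(A)=0$. If $\Hd(A)>0$, then \eqref{equi} holds for all $\omega_N\subset A$ with $E_d(\omega_N)/\En_d(A,N)\to1$.
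\end{theorem}

\noindent{\bf Remark.} $(\Hd,d)$-rectifiability alone is not enough. Let $A$ be the union of $[0,1]^d\times\{0\}$ and the layers $([0,1]^d\cap2^{-k}\Z^d)\times\{1/k\}$, $k\ge1$. Place a grid of about $N/m$ points on each of $m$ consecutive layers, starting from $k=\lceil\log_2N\rceil$. The energy is at most $Cm^{-1}N^2\log N+O_m(N^2\log\log N)$. Hence the limit in \eqref{critical} is $0$, although $\Hd(A)=1$.

\medskip
For $0<\theta\le1$, we call a nonempty compact set $A$ {\bf $\theta$-regular} if it carries a finite Borel measure $\tau$ such that, for some $C_0>0$ and $0<a<1$,
\begin{equation}\label{reg}
\theta r^d(1-C_0r^a)\le\tau(B(x,r))\le r^d(1+C_0r^a)\qquad(x\in A,\ r>0).
\end{equation}
Here $B(x,r)$ is the open ball. Every Ahlfors regular compact set of dimension $d$ is $\theta$-regular for some $\theta>0$. By a {\bf closed manifold} we mean a compact $d$-dimensional submanifold of $\R^p$ without boundary. A closed $C^2$ manifold is $1$-regular, with $\tau=\sigma/\beta$.

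\begin{theorem}\label{main2}
If $A$ is $\theta$-regular, then there is $c>0$ such that all optimal $d$-energy configurations on $A$ satisfy
\[
\delta(\omega_N^*)\ge c\,\bigl(N(\log N)^{1-\theta}\bigr)^{-1/d}\qquad(N\ge2).
\]
\end{theorem}

This bound is sharp. We write $u\asymp v$ if $u/v$ stays between two positive constants that depend only on $A$.

\begin{theorem}\label{main3}
Let $\omega_N^*$, $N\ge2$, be optimal $d$-energy configurations on $A$.
\begin{enumerate}
\item[(i)] If $A$ is a closed $C^2$ manifold, then $\delta(\omega_N^*)\asymp\rho(\omega_N^*,A)\asymp N^{-1/d}$.
\item[(ii)] Let $A\subset\R^d$ be a convex body. Suppose either that $A$ is a polytope and $\theta$ is its smallest solid angle at a vertex, as a fraction of the full angle, or that $\partial A$ is $C^2$ and $\theta=1/2$. Then
\[
\delta(\omega_N^*)\asymp\bigl(N(\log N)^{1-\theta}\bigr)^{-1/d}.
\]
\end{enumerate}
\end{theorem}

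\noindent{\bf Remark.} For a cube, $\theta=2^{-d}$. When $d\ge2$ there are simplices with $\theta$ arbitrarily small, so no smaller power of the logarithm is valid in the generality of Theorem~\ref{known2}.

\medskip
Now let $A$ be a closed $C^\infty$ manifold and let $\alpha:=s-d\in[0,1)$. Put $\chi(r):=r^{-\alpha}/\alpha$ if $\alpha>0$, and $\chi(r):=\log(1/r)$ if $\alpha=0$. Define the finite parts
\begin{equation}\label{Vs}
v_s(x):=\lim_{r\to0}\Bigl(\int_{|y-x|\ge r}\frac{d\sigma(y)}{|x-y|^s}-d\beta\,\chi(r)\Bigr),
\qquad V_s(A):=\frac1{\Hd(A)^2}\int v_s\,d\sigma .
\end{equation}
The limit exists because $\sigma(B(x,r))=\beta r^d+O(r^{d+2})$. We call $A$ {\bf flat} if its Riemannian curvature vanishes, as it does for a product of closed curves.

\begin{theorem}\label{main4}
Let $A$ be a closed $C^\infty$ manifold. There is a constant $C_d^*$, depending only on $d$, such that
\begin{equation}\label{two1}
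\En_d(A,N)=\frac{N^2}{\Hd(A)}\Bigl(\beta\log\frac N{\Hd(A)}+C_d^*\Bigr)+V_d(A)N^2+o(N^2).
\end{equation}
For $d<s<d+2/3$,
\begin{equation}\label{two2}
\En_s(A,N)=\frac{C_{s,d}}{\Hd(A)^{s/d}}N^{1+s/d}+V_s(A)N^2+o(N^2).
\end{equation}
Moreover, \eqref{two2} holds for $d<s<d+4/5$ if $A=S^d$, and for $d<s<d+1$ if $A$ is flat.
\end{theorem}

A lattice $\Lambda\subset\R^d$ of covolume one is {\bf universally optimal} if
\[
\liminf_{R\to\infty}\frac1{\beta R^d}\sum_{x\ne y\in X\cap B(0,R)}f(|x-y|^2)\ \ge\sum_{0\ne v\in\Lambda}f(|v|^2)
\]
for every completely monotone $f$ on $(0,\infty)$ and every $X\subset\R^d$ with $\#(X\cap B(0,R))/(\beta R^d)\to1$. This property was proved for the $E_8$ and Leech lattices in \cite{CKMRV}, and for the hexagonal lattice in the recent preprint \cite{OAI}. Let $\zeta_\Lambda(s):=\sum_{0\ne v\in\Lambda}|v|^{-s}$, and let $\gamma$ be Euler's constant.

\begin{corollary}\label{cor}
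If $\Lambda\subset\R^d$ is universally optimal, then
\[
C_d^*=\lim_{s\to d^+}\Bigl(\zeta_\Lambda(s)-\frac{d\beta}{s-d}\Bigr).
\]
In particular, the universal optimality of the hexagonal lattice gives
\[
\En_2(S^2,N)=\frac14N^2\log N+\Bigl(\frac\gamma2+\frac{\log3}8-\frac34\log\frac{\Gamma(1/3)}{\Gamma(2/3)}\Bigr)N^2+o(N^2).
\]
\end{corollary}

\noindent{\bf Remarks.}
\begin{enumerate}
\item[(i)] The last coefficient is the number $-0.085768\ldots$ conjectured in \cite{BrHS}. The upper bound in this formula is due to Steinerberger \cite{St}. This evaluation is the only statement of the paper that relies on \cite{OAI}.
\item[(ii)] The prediction of \cite{BrHS} for the sphere extends to $d<s<d+2$. We do not reach that range, and we do not claim that $2/3$ and $4/5$ are sharp. Nor do we estimate the remainders beyond $o(N^2)$.
\end{enumerate}

Section~\ref{sec:basic} collects some elementary tools. Theorem~\ref{main1} is proved in Section~\ref{sec:rect}, and Theorems~\ref{main2} and~\ref{main3} in Section~\ref{sec:sep}. Section~\ref{sec:comp} compares configurations on a manifold with point processes in $\R^d$. Section~\ref{sec:second} deduces Theorem~\ref{main4} and Corollary~\ref{cor}.

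\section{Basic Lemmas}\label{sec:basic}

The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on $A$ and $s$, but not on $N$ or on any of the scales introduced below.

For $r>0$ and finite measures $\mu,\nu$ on $\R^p$, set
\[
g_r(x):=r^{-d}e^{-\pi|x|^2/r^2},\qquad
\langle\mu,\nu\rangle_r:=\iint g_r(x-y)\,d\mu(x)\,d\nu(y).
\]
A change of variables gives
\begin{equation}\label{gauss}
|x|^{-d}=d\beta\int_0^\infty g_r(x)\,\frac{dr}r .
\end{equation}
Since Gaussians are positive definite,
\begin{equation}\label{pd}
\langle\mu,\mu\rangle_r\ge2\langle\mu,\nu\rangle_r-\langle\nu,\nu\rangle_r .
\end{equation}
The second part of the next lemma is the averaging argument of \cite{KS} and \cite[Section 6]{HS}.

\begin{lemma}\label{basic}
Let $A$ be $\theta$-regular and let $X\subset A$ be finite.
\begin{enumerate}
\item[(i)] If $0<\delta\le1$ and the points of $X$ are at least $c\delta$ apart, then $\#(X\cap B(x,v))\le C(v/\delta)^d$ for $x\in A$ and $v\ge\delta$.
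\item[(ii)] If $\#X\le n$ and $n\ge2$, there is $y\in A$ for which $\sum_{x\in X}|y-x|^{-s}$ is at most $Cn^{s/d}$ if $s>d$, and at most $Cn\log n$ if $s=d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{reg}, $\tau(B(x,r))\le Cr^d$ for all $r$, and $\tau(B(x,r))\ge cr^d$ for $r\le1$. Counting disjoint balls gives (i). For (ii), remove from $A$ the balls of radius $cn^{-1/d}$ about the points of $X$. If $c$ is small, half of the measure remains, and the mean of the sum over the remaining set satisfies the stated bound.
\end{proof}

\section{Rectifiable sets}\label{sec:rect}

We treat each scale in \eqref{gauss} separately. This allows the exceptional part of $A$ to depend on the scale. Its size is controlled through the Minkowski content, an idea used for $s>d$ in \cite{BHS08}.

\begin{lemma}\label{liminf}
Let $A$ be as in Theorem~\ref{main1}. Suppose that $r_j\to0$ and that $\mu_j$ are probability measures on $A$ converging weak-star to $\mu$. Then, for every continuous $f\ge0$ on $A$,
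\[
\liminf_{j\to\infty}\,\langle\mu_j,\mu_j\rangle_{r_j}\ge2\int f\,d\mu-\int f^2\,d\sigma .
\]
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $\langle\mu_j,\mu_j\rangle_{r_j}\le Q<\infty$. Constants in this proof may depend on $f$. Fix $\eps,\eta\in(0,1)$.

A rectifiable set has density one almost everywhere \cite[3.2.19]{Fed}. Hence $g_r*(h\sigma)\to h$ $\sigma$-a.e.\ as $r\to0$, for every bounded Borel function $h$. Two applications of Egorov's theorem give compact sets $K'\subset K\subset A$ with $\sigma(A\setminus K')<\eps$ such that, with $\nu:=f\sigma|_K$,
\[
g_r*(f\sigma)\to f\ \text{ uniformly on }K,\qquad g_r*\nu\to f\ \text{ uniformly on }K'.
\]
The first statement gives $\limsup_{r\to0}\langle\nu,\nu\rangle_r\le\int f^2d\sigma$.

Let $Z_r:=\{x'\in A:\dist(x',K')>\eta r\}$. If $x'\in A\setminus Z_r$, choose $x\in K'$ with $|x-x'|\le\eta r$. Then $|x'-y|^2\le(1+\eta)|x-y|^2+2\eta r^2$ for all $y$. Therefore, uniformly in such $x'$,
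\begin{equation}\label{good}
g_r*\nu(x')\ge e^{-2\pi\eta}(1+\eta)^{-d/2}\,g_{r/\sqrt{1+\eta}}*\nu(x)\ge f(x')-C\eta-o(1).
\end{equation}

Next take a maximal subset of $Z_r$ whose points are at least $\eta r$ apart, and let $n$ be its cardinality. The balls of radius $\eta r/2$ about these points are disjoint and lie in $A(\eta r/2)\setminus K'(\eta r/2)$. The lower Minkowski content of the compact rectifiable set $K'$ is at least $\Hd(K')$ \cite[Proposition 2.101]{AFP}, while $\Md(A)=\Hd(A)$. So for small $r$ we have $n(\eta r)^p\le C\eps(\eta r)^{p-d}$.

Split $Z_r$ into $n$ Borel sets $Z^i$ of diameter at most $2r$. For $r=r_j$ and large $j$,
\[
\mu_j(Z_r)^2\le n\sum_i\mu_j(Z^i)^2\le Cnr^d\langle\mu_j,\mu_j\rangle_r\le CQ\eps\eta^{-d}.
\]
Together with \eqref{good} this yields
\[
\liminf_{j\to\infty}\,\langle\mu_j,\nu\rangle_{r_j}\ge\int f\,d\mu-C\eta-C(Q\eps\eta^{-d})^{1/2}.
\]
Apply \eqref{pd}, and let $\eps\to0$ and then $\eta\to0$.
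\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The inequality $\limsup\En_d(A,N)/(N^2\log N)\le\beta/\Hd(A)$ holds for every compact $(\Hd,d)$-rectifiable set \cite[Proposition 8.2]{HS}.

Let $\mu_N$ be the normalized counting measure of $\omega_N\subset A$, and let $r_N$ minimize $\langle\mu_N,\mu_N\rangle_r$ over $N^{-1/d}\le r\le1/\log N$. By \eqref{gauss},
\begin{align*}
E_d(\omega_N)&\ge d\beta\int_{N^{-1/d}}^{1/\log N}\bigl(N^2\langle\mu_N,\mu_N\rangle_r-Nr^{-d}\bigr)\frac{dr}r\\
&\ge\beta N^2(\log N-d\log\log N)\,\langle\mu_N,\mu_N\rangle_{r_N}-\beta N^2 .
\end{align*}
Along any subsequence for which $\mu_N\to\mu$, Lemma~\ref{liminf} gives
\begin{equation}\label{dual}
\liminf\frac{E_d(\omega_N)}{N^2\log N}\ge\beta\Bigl(2\int f\,d\mu-\int f^2\,d\sigma\Bigr).
\end{equation}
Take $f=1/\Hd(A)$, or an arbitrarily large constant if $\Hd(A)=0$. This proves \eqref{critical}.

Now suppose that $\Hd(A)>0$ and $E_d(\omega_N)/\En_d(A,N)\to1$. Take $f=1/\Hd(A)+th$ in \eqref{dual}, with $h$ continuous and $|t|$ small. We obtain
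\[
2t\Bigl(\int h\,d\mu-\frac1{\Hd(A)}\int h\,d\sigma\Bigr)\le t^2\int h^2\,d\sigma
\]
for both signs of $t$. Hence $\mu=\sigma/\Hd(A)$, which is \eqref{equi}.
\end{proof}

\section{Separation}\label{sec:sep}

The proof of Theorem~\ref{known2} compares the potential at a point of $\omega_N^*$ with its mean over $A$. We make such a comparison at every scale $R$. The result is a differential inequality for the part of the potential that comes from distances below $R$.

Let $A$ be $\theta$-regular. Fix a point $z\in A$, a number $\delta$ with $M:=\delta^{-d}>e^2$, and a finite set $X\subset A$ whose points are at least $c\delta$ apart. For $0\le T\le\log M$, put
\[
R:=\delta e^{T/d}\in[\delta,1],\qquad w(x):=R+|x-z|,\qquad\phi(x):=R\,w(x)^{-d-1},
\]
and
\[
K(T):=\sum_{x\in X}w(x)^{-d},\qquad\Phi(T):=\sum_{x\in X}\phi(x)=-K'(T),\qquad m(T):=\int\phi\,d\tau .
\]

\begin{lemma}\label{weights}
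We have $\Phi\le CM$ and $m\ge\max(c,\theta-CR^a)$. If $\tau(B(z,t))\le\theta t^d(1+Ct^a)$ for all $t>0$, then also $m\le\theta+CR^a$. For $T\ge2$,
\begin{equation}\label{logsum}
\sum_{x\in X}\phi(x)\log\frac{w(x)}R\le3\Phi\log T+CMT^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}(i), the points with $2^kR\le w(x)<2^{k+1}R$ contribute at most $CM2^{-k}$ to $\Phi$. This gives $\Phi\le CM$. It also gives \eqref{logsum}, on splitting the sum at $w(x)=T^3R$. Next,
\[
m=(d+1)\int_0^\infty\frac{R\,\tau(B(z,t))}{(R+t)^{d+2}}\,dt .
\]
If $\tau(B(z,t))$ is replaced by $t^d$, the right side becomes $1$. If it is replaced by $t^{d+a}$, the right side becomes $CR^a$. Finally, $m\ge c$ because $\phi\ge cR^{-d}$ on $B(z,R)$.
\end{proof}

In the following estimate it is essential that the coefficient of $\log(R/r)$ is exactly $d$.

\begin{lemma}\label{key}
For $x\in A$ and $0<r\le R/2$,
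\[
\int_{|y-x|\ge r}\bigl(|y-x|^{-d}-w(x)^{-d}\bigr)_+\,\phi(y)\,d\tau(y)
\le\phi(x)\Bigl(d\log\frac Rr+C+C\log\frac{w(x)}R\Bigr).
\]
\end{lemma}

\begin{proof}
Write $v=w(x)$; note that $v\le C$. The integrand vanishes for $|y-x|\ge v$.

For $r\le|y-x|\le v/2$ we have $\phi(y)\le\phi(x)(1+C|y-x|/v)$. Integration by parts and \eqref{reg} give
\[
\int_{r\le|y-x|\le v/2}\frac{d\tau(y)}{|y-x|^d}\le d\log\frac vr+C,\qquad
\int_{|y-x|\le v/2}\frac{d\tau(y)}{|y-x|^{d-1}}\le Cv .
\]
So this region contributes at most $\phi(x)(d\log(v/r)+C)$.

For $v/2<|y-x|<v$ we have $v-|y-x|\le w(y)\le2v$. Hence $|y-x|^{-d}-v^{-d}\le Cv^{-d-1}w(y)$, and this region contributes at most
\[
CRv^{-d-1}\int_{w(y)\le2v}w(y)^{-d}\,d\tau(y)\le C\phi(x)\Bigl(1+\log\frac vR\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $\delta=\delta(\omega_N^*)$. We may assume that $M=\delta^{-d}>\max(N,e^2)$. Let $z\in\omega_N^*$ have a neighbor at distance $\delta$, and put
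\[
X:=\omega_N^*\setminus\{z\},\qquad U(y):=\sum_{x\in X}|y-x|^{-d}.
\]
By optimality, $U(z)\le U(y)$ for all $y\in A$. In particular $U(z)\le CN\log N$ by Lemma~\ref{basic}(ii). Define
\[
S(T):=U(z)-K(T)=\sum_{x\in X}\bigl(|x-z|^{-d}-w(x)^{-d}\bigr).
\]
Then $S'=\Phi$. All terms of $S$ are positive, and the term of the nearest neighbor shows that $S\ge M/2$.

For $2\le T\le\log M$, let $r:=\frac12\delta T^{-1/d}$ and $\Omega:=A\setminus\bigcup_{x\in X}B(x,r)$. Since $\phi\le C\phi(x)$ on $B(x,r)$,
\[
\int_\Omega\phi\,d\tau\ge m-Cr^d\Phi\ge\theta-CR^a-C/T .
\]
Integrate the inequality $S\le U(y)-K$ over $\Omega$ against $\phi\,d\tau$. Lemma~\ref{key} and \eqref{logsum} give
\[
(\theta-CR^a-C/T)\,S\le(T+C\log T)\,S'+CMT^{-2}.
\]
Because $M\le2S$, it follows that
\[
\frac{S'}S\ge\frac\theta T-C\frac{\log T}{T^2}-CR^a .
\]
The last two terms have bounded integrals over $[2,\log M]$, since $R$ grows exponentially in $T$ and $R\le1$. Therefore
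\[
cM(\log M)^\theta\le S(\log M)\le U(z)\le CN\log N .
\]
As $M>N$, we conclude that $M\le CN(\log N)^{1-\theta}$.
\end{proof}

To show that this bound is attained, we prove the reverse differential inequality.

\begin{proof}[Proof of Theorem~\ref{main3}]
Put $\tau=\sigma/\beta$, and put $\theta=1$ in case (i). In every case $A$ is $\theta$-regular. For a polytope this holds because $x\mapsto\sigma(B(x,r))^{1/d}$ is concave on $A$ by the Brunn--Minkowski inequality, and so is least at a vertex. For a $C^2$ body it holds because each point of $A$ lies in a closed ball of fixed radius contained in $A$.

Let $z$ be an arbitrary point of $A$ in case (i). In case (ii), let $z$ be a vertex of smallest angle, or any boundary point if $\partial A$ is $C^2$. Then $m\le\theta+CR^a$ by Lemma~\ref{weights}. For large $N$, take
\[
X:=\omega_N^*,\qquad M:=N(\log N)^{1-\theta},\qquad\delta:=M^{-1/d}.
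\]
The points of $X$ are at least $c\delta$ apart by Theorem~\ref{main2}. We shall show that $B(z,C\delta)$ contains two points of $X$, with $C$ independent of $z$. This gives all the upper bounds. The lower bounds come from Theorem~\ref{main2} and, for $\rho$, from comparing volumes.

Now define $S(T):=K(0)-K(T)$. Then $S'=\Phi$ and $0\le S\le CMT$.

\smallskip
{\it Step 1: the potential from above.} Since $B(z,2\delta)$ contains at most $C$ points of $X$, some $z'\in A\cap B(z,\delta)$ has distance at least $c\delta$ from $X$. For $y\in X$,
\[
|z'-y|^{-d}\le(\delta+|z-y|)^{-d}+C\delta(\delta+|z-y|)^{-d-1}.
\]
Moving a point $x\in X$ to $z'$ cannot lower the energy, so
\begin{equation}\label{step1}
\sum_{y\in X\setminus\{x\}}|x-y|^{-d}\le K(0)+CM\qquad(x\in X).
\end{equation}
Summing over $x$ and using \eqref{critical} and $M=o(N\log N)$, we get $K(0)\ge cN\log N$. Also $K(\log M)\le N$. Hence
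\begin{equation}\label{top}
S(\log M)\ge cN\log N\ge cM(\log M)^\theta .
\end{equation}

\smallskip
{\it Step 2: removing the far field.} From \eqref{gauss} and $g_r(x)\le Cr|x|^{-d-1}$ we have
\[
d\beta\int_R^\infty g_r(x)\frac{dr}r\ge(R+|x|)^{-d}-CR(R+|x|)^{-d-1};
\]
for $|x|\le R$ this is trivial when $C\ge2$. Moreover, for $x\in X$,
\[
\sum_{y\in X}(R+|x-y|)^{-d}\ge K(T)-CM\Bigl(1+\log\frac{w(x)}R\Bigr).
\]
Indeed, the terms of $K(T)$ with $w(y)\le2w(x)$ add up to at most $CM(1+\log(w(x)/R))$. For the others, $w(y)^{-d}-(R+|x-y|)^{-d}\le d\,w(x)w(y)^{-d-1}$, and these bounds add up to at most $CM$. Insert both estimates in \eqref{step1}. Including the term $y=x$ costs at most $\beta M$, so
\[
d\beta\int_\delta^R\sum_{y\in X}g_r(x-y)\frac{dr}r\le S(T)+CM\Bigl(1+\log\frac{w(x)}R\Bigr).
\]
Let $\psi:=\sqrt\phi$ and $\mu:=\sum_{x\in X}\delta_x$. Multiply by $\phi(x)$, sum over $x$, and use \eqref{logsum} and $2\psi(x)\psi(y)\le\phi(x)+\phi(y)$. For $T\ge2$ we obtain
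\begin{equation}\label{step2}
d\beta\int_\delta^R\langle\psi\mu,\psi\mu\rangle_r\frac{dr}r\le\Phi S+CM\Phi\log T+CM^2T^{-2}.
\end{equation}

\smallskip
{\it Step 3: the near field from below.} Let $\delta\le r\le R$ and $P_r:=g_r*\sigma$. We claim that
\begin{equation}\label{Pr}
P_r\le1+Cr\ \text{ on }A,\qquad\sum_{x\in X}\phi(x)P_r(x)\ge\Phi-CMr/R .
\end{equation}
In case (i) this follows from $|P_r-1|\le Cr$. In case (ii), $0\le1-P_r(x)\le Ce^{-\dist(x,\partial A)/r}$. By convexity and separation, for $u,v\ge\delta$ at most $CMuv^{d-1}$ points of $X\cap B(z,v)$ lie within $u$ of $\partial A$. So the sum of $1-P_r$ over $X\cap B(z,v)$ is at most $CMrv^{d-1}$. Summing over the shells $v=2^kR$ gives \eqref{Pr}.

Since $\psi(y)\ge\psi(x)(1-C|x-y|/R)$, the estimates \eqref{Pr} imply
\[
\langle\psi\mu,\psi\sigma\rangle_r\ge\Phi-CMr/R,\qquad
\langle\psi\sigma,\psi\sigma\rangle_r\le\int\phi P_r\,d\sigma\le(1+Cr)\beta m .
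\]
Apply \eqref{pd} to the measures $\psi\mu$ and $(\Phi/(\beta m))\,\psi\sigma$. Using $\Phi\le CM$, $m\ge c$ and $R\le1$, we get
\[
\langle\psi\mu,\psi\mu\rangle_r\ge\frac{\Phi^2}{\beta m}-CM\Phi\frac rR .
\]
Thus the left side of \eqref{step2} is at least $\Phi^2T/m-CM\Phi$.

\smallskip
{\it Step 4: integration.} If $\Phi\ge M/T$, divide \eqref{step2} by $\Phi/m$ to obtain
\[
TS'\le\theta S+CMTR^a+CM\log T .
\]
If $\Phi<M/T$, this inequality is trivial. Divide it by $T^{1+\theta}$ and integrate from $T_0\ge2$ to $\log M$. By \eqref{top},
\[
S(T_0)\ge M(cT_0^\theta-C\log T_0).
\]
Let $R_0:=\delta e^{T_0/d}$. Each point of $X$ contributes at most $M$ to $S(T_0)$. The points outside $B(z,R_0)$ together contribute at most $\sum dR_0|x-z|^{-d-1}\le CM$. Therefore
\[
\#(X\cap B(z,R_0))\ge cT_0^\theta-C\log T_0 ,
\]
with constants independent of $T_0$. For a large fixed $T_0$, the right side is at least $2$.
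\end{proof}

\section{Comparison with Euclidean space}\label{sec:comp}

From now on $A$ is a closed $C^\infty$ manifold and $\alpha=s-d\in[0,1)$. We put $q=1$ in general and $q=2$ if $A=S^d$. If $A$ is flat, $q$ may be any fixed positive integer. Set
\[
L:=(N/\Hd(A))^{1/d},\qquad A_L:=LA,\qquad\sigma_L:=\Hd|_{A_L},
\]
so that $A_L$ has measure $N$. For $\lambda>0$ we split the kernel as $t^{-s}=Y_\lambda(t)+k_\lambda(t)$, where
\[
Y_\lambda(t):=t^{-s}e^{-\lambda t},\qquad k_\lambda(t):=t^{-s}(1-e^{-\lambda t}).
\]
We shall cut space into random cells in such a way that $Y_\lambda$ is the mean interaction within cells and $k_\lambda$ is the mean interaction between cells. Localization with a positive definite remainder goes back to Conlon, Lieb and Yau \cite{CLY} and Graf and Schenker \cite{GS} for Coulomb systems; see \cite{CP} for Riesz kernels with $s<d$. The method is available here because $k_\lambda$ is locally integrable in dimension $d$ for $s<d+1$.

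Define
\[
b(\lambda):=\begin{cases}d\beta\,\Gamma(1-\alpha)\lambda^\alpha/\alpha,&\alpha>0,\\ d\beta(\log\lambda+\gamma),&\alpha=0,\end{cases}
\qquad
h(L):=\begin{cases}L^{-\alpha}\Hd(A)V_s(A),&\alpha>0,\\ d\beta\log L+\Hd(A)V_d(A),&\alpha=0.\end{cases}
\]
In both cases
\begin{equation}\label{frullani}
\int_{\R^d}Y_{\lambda'}(|\xi|)(1-e^{-\lambda|\xi|})\,d\xi=b(\lambda+\lambda')-b(\lambda').
\end{equation}

A stationary simple point process $\Xi$ in $\R^d$ has a pair measure $\kappa$, determined by
\[
\Ex\sum_{u\ne v\in\Xi}\Theta(u,v)=\iint\Theta(u,u+\xi)\,du\,d\kappa(\xi)\qquad(\Theta\ge0).
\]
Its $Y_\lambda$-energy per unit volume is $W_\lambda(\Xi):=\int Y_\lambda(|\xi|)\,d\kappa(\xi)$. Let $W(\lambda)$ be the infimum of $W_\lambda(\Xi)$ over all such processes of intensity one, and set
\[
e(\lambda):=W(\lambda)+b(\lambda).
\]
This number does not depend on $A$. Throughout the section,
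\begin{equation}\label{param}
L^{-2q/(2q+1)}\le\lambda\le\tfrac12,\qquad D:=\lambda^{-1}\log^2L,\qquad\eps:=(D/L)^2 .
\end{equation}
All estimates are for $L\to\infty$, uniformly in such $\lambda$. A random translate of $\Z^d$ shows that $W(\lambda)\le C\log L$. We write $\Delta$ for any error of the form
\[
\Delta=C\lambda+C\eps^q\log^2L+o(L^{-\alpha}).
\]

\begin{proposition}\label{compare}
Under \eqref{param} the following hold.
\begin{enumerate}
\item[(i)] There is a random finite set $Z\subset A_L$ with
\[
\Ex\,\#Z=N(1+O(\eps^q)),\qquad\Ex\,E_s(Z)\le N\bigl(e(\lambda)+h(L)+\Delta\bigr).
\]
\item[(ii)] $\En_s(A_L,N)\ge N\bigl(e(\lambda)+h(L)-\Delta\bigr)$.
\end{enumerate}
\end{proposition}

In the proof, $X:=L\omega_N^*$ is an optimal configuration on $A_L$. By Theorem~\ref{known2} if $s>d$, and by Theorem~\ref{main2} if $s=d$, its points are at least $c$ apart.

\subsection{The long-range part}

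\begin{lemma}\label{long}
We have
\[
\frac1N\iint k_\lambda(|x-y|)\,d\sigma_L\,d\sigma_L=b(\lambda)+h(L)+o(L^{-\alpha})
\]
and
\[
\frac1N\sum_{x\ne y\in X}k_\lambda(|x-y|)\ge b(\lambda)+h(L)-C\lambda-o(L^{-\alpha}).
\]
The same holds with $2\lambda$ in place of $\lambda$.
\end{lemma}

\begin{proof}
For $x\in A$ let $r_x(t):=\sigma(B(x,t))-\beta\min(t,1)^d=O(\min(t^{d+2},1))$. Then
\[
\int k_\ell(|x-y|)\,d\sigma(y)=d\beta\int_0^1k_\ell(t)t^{d-1}dt-\int_0^\infty k_\ell'(t)r_x(t)\,dt .
\]
As $\ell\to\infty$, the first term is $b(\ell)-d\beta\chi(1)+o(1)$. Since $|k_\ell'(t)|\le Ct^{-s-1}$, the second term, with its sign, tends to $s\int_0^\infty t^{-s-1}r_x(t)\,dt$ uniformly in $x$. The same integration by parts in \eqref{Vs} shows that the total is $b(\ell)+v_s(x)+o(1)$. In particular, $v_s$ is continuous. Taking $\ell=\lambda L$ and rescaling, we get, uniformly for $x\in A_L$,
\begin{equation}\label{pot}
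\int k_\lambda(|x-y|)\,d\sigma_L(y)=b(\lambda)+h(L)+L^{-\alpha}\bigl(v_s(x/L)-\Hd(A)V_s(A)+o(1)\bigr).
\end{equation}
Integrating over $x$ gives the first assertion.

The function $k_\lambda(t)=t^{1-s}\int_0^\lambda e^{-ut}du$ is completely monotone in $t$, and hence in $t^2$. So $\tilde k(t):=k_\lambda(\sqrt{1+t^2})$ is a positive mixture of Gaussians. It satisfies $\tilde k(0)\le\lambda$ and
\[
0\le k_\lambda(t)-\tilde k(t)\le C\lambda\min(t^{1-s},t^{-1-s}).
\]
Because $\alpha<1$, it follows that $\int(k_\lambda-\tilde k)(|x-y|)\,d\sigma_L(y)\le C\lambda$. Apply \eqref{pd}, with the kernel $\tilde k$, to the counting measure of $X$ and to $\sigma_L$. This gives
\[
\sum_{x\ne y\in X}k_\lambda(|x-y|)\ge2\sum_{x\in X}\int k_\lambda(|x-y|)\,d\sigma_L(y)-\iint k_\lambda\,d\sigma_L\,d\sigma_L-C\lambda N .
\]
By \eqref{equi}, the mean of $v_s$ over $\omega_N^*$ tends to $\Hd(A)V_s(A)$. The second assertion now follows from \eqref{pot}.
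\end{proof}

\subsection{Charts and random cells}

A {\bf frame} at $z\in A_L$ is a linear isometry $f$ from $\R^d$ onto the tangent space at $z$. It defines the chart $\Psi_f(u):=\exp_z(fu)$ for $|u|<10D$. On the sphere we use instead the equal-area chart
\[
\Psi_f(u):=\exp_z\bigl(\vartheta(|u|)\,fu/|u|\bigr),
\]
where $\vartheta(t)$ is the geodesic radius of a cap of measure $\beta t^d$. Here $\vartheta(t)/t$ is a smooth function of $t^2/L^2$, equal to $1$ at $0$.

In either chart the metric tensor is $I+O(\eps)$ and the Christoffel symbols are $O(\eps/D)$. Let $x=\Psi_f(u)$, and let $f_u$ be the frame at $x$ obtained by parallel transport of $f$ along the radial geodesic. The derivative of $\Psi_f$ at $u$ is then $f_uS$, with a matrix $S=S(f,u)=I+O(\eps)$. For $|u|,|\xi|\le3D$, the geodesic equation gives
\begin{equation}\label{geo}
\begin{split}
\exp_x^{-1}\Psi_f(u+\xi)&=f_uS\xi+O(\eps|\xi|^2/D),\\
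|\Psi_f(u+\xi)-x|&=|S\xi|\,\bigl(1+O(\eps|\xi|/D)\bigr).
\end{split}
\end{equation}
The second line also uses that chord and geodesic distance differ by a factor $1+O(|\xi|^2/L^2)$. Note that $1/D\le\lambda$.

If $A$ is flat, then $S=I$. On the sphere, $S$ does not depend on $f$ and $\det S=1$, so $S-I$ and $S^{-1}-I$ have trace $O(\eps^2)$. In all three cases, therefore, for a uniformly distributed unit vector $\upsilon\in\R^d$,
\begin{equation}\label{strain}
\det S=1+O(\eps^q),\qquad\Ex\,|S^{\pm1}\upsilon|^{-s}=1+O(\eps^q).
\end{equation}

We cut $\R^n$, where $n=d$ or $n=p$, by a stationary isotropic Poisson process of hyperplanes (see \cite{SW}). It is normalized so that a segment of length $t$ meets $\lambda t$ hyperplanes on average. Two points at distance $t$ then lie in the same cell with probability $e^{-\lambda t}$. A ball of radius $t$ meets a hyperplane with probability at most $C\lambda t$.

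Call a cell {\bf small} if its diameter is at most $D$. The cell of a given point $x$ is small whenever the process has a hyperplane close to each facet of a cube of side $cD$ centered at $x$. Each of these $2n$ events fails with probability at most $e^{-c\lambda D}$. So the cell of $x$ fails to be small with probability $O(e^{-c\log^2L})=O(\eps^q)$.

For $0<t\le2D$ put $\eta(t):=t^{-s}(\eps^q+\eps\lambda t)$, and put $\eta(t):=0$ for $t>2D$.

\begin{lemma}\label{pair}
Let $x\in\R^n$, let $P$ be the cell of $x$, and let $0<t\le2D$. Let $x_0$ be a random point, independent of the hyperplanes, with $|x_0-x|=t(1+O(\eps))$. Suppose that, on the event that $P$ is small, $x_1$ is a random point with
\[
|x_1-x_0|\le C\eps t,\qquad\Ex\bigl[\,|x_1-x|^{-s}\bigm|P\,\bigr]\le t^{-s}+C\eta(t).
\]
Then
\[
\Ex\bigl[\,|x_1-x|^{-s};\ P\text{ small},\ x_1\in P\,\bigr]\le Y_\lambda(t)+C\eta(t).
\]
\end{lemma}

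\begin{proof}
Let $G$ be the event that $P$ is small and $x_1\in P$. On $G$, either $x_0\in P$ or a hyperplane meets $B(x_0,C\eps t)$. Hence $\Pr(G)\le e^{-\lambda t}+C\eps\lambda t$.

Write $|x_1-x|^{-s}=t^{-s}(1+\zeta)$, so that $|\zeta|\le C\eps$. If $P$ is small and $x_1\notin P$, then a hyperplane meets $B(x,2t)$. Thus
\[
\Ex[\zeta;G]\le\Ex[\zeta;P\text{ small}]+C\eps\lambda t\le C(\eps^q+\eps\lambda t).
\]
Add the two estimates.
\end{proof}

The errors $\eta$ will be summed as follows. Suppose that a measure $\kappa$ satisfies
\begin{equation}\label{growth}
\int_{|\xi|\le1}|\xi|^{-s}d\kappa\le C\log L,\qquad\kappa(B(0,r))\le Cr^d\log L\quad(r\ge1).
\end{equation}
Summation over dyadic shells gives
\begin{equation}\label{err}
\int\eta(|\xi|)\,d\kappa\le C(\eps^q+\eps\lambda D^{1-\alpha})\log^2L\le\Delta .
\end{equation}
For the last inequality, note that $\eps\lambda D^{1-\alpha}=L^{-\alpha}(D/L)^{2-\alpha}\log^2L$, and that $D/L$ is at most a fixed negative power of $L$.

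\subsection{Proof of Proposition~\ref{compare}}

\begin{proof}[Proof of (i)]
Choose $\Xi$ of intensity one with $W_\lambda(\Xi)\le W(\lambda)+\lambda$. After a random orthogonal transformation, its pair measure $\kappa$ is rotation invariant. The number of points of $\Xi$ in a unit cube has second moment at most $1+CW_\lambda(\Xi)\le C\log L$. By this and the Cauchy--Schwarz inequality, $\kappa$ satisfies \eqref{growth}.

Cut $\R^p$ into random cells. For each small cell $P$ that meets $A_L$, choose measurably a frame $f(P)$ at a point of $P\cap A_L$, and take an independent copy $\Xi_P$ of $\Xi$. Let
\[
Z:=\bigcup_P\,P\cap\Psi_{f(P)}\bigl(\Xi_P\cap B(0,10D)\bigr).
\]
Given the hyperplanes, $Z$ has intensity $(1+O(\eps^q))\sigma_L$ on the small cells, by \eqref{strain}. This gives the formula for $\Ex\,\#Z$.

By independence, the expected energy of the pairs in different cells is at most
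\[
(1+C\eps^q)\iint k_\lambda\,d\sigma_L\,d\sigma_L\le N(b(\lambda)+h(L)+\Delta).
\]
Here we used Lemma~\ref{long}, which also shows that the double integral is $O(N\log L)$.

For the pairs in a common cell, change variables by $x=\Psi_f(u)$. Their expected energy is at most
\[
(1+C\eps^q)\int_{A_L}\int_{|\xi|\le2D}\Ex\bigl[\,|x_1-x|^{-s};\ P\text{ small},\ x_1\in P\,\bigr]\,d\kappa(\xi)\,d\sigma_L(x),
\]
where $P$ is the cell of $x$, $f=f(P)$, $u=\Psi_f^{-1}(x)$ and $x_1=\Psi_f(u+\xi)$. Since $\kappa$ is rotation invariant, we may replace $\xi$ by $tf_u^{-1}\upsilon$. Here $t=|\xi|$, and $\upsilon$ is a uniform unit tangent vector at $x$, independent of the hyperplanes. By \eqref{geo} and \eqref{strain}, Lemma~\ref{pair} applies with $x_0=\exp_x(t\upsilon)$. With \eqref{err}, it bounds this part of the energy by $N(W(\lambda)+\Delta)$. Adding the two parts proves (i).
\end{proof}

\begin{proof}[Proof of (ii)]
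This time cut $\R^d$ into random cells. For each small cell $P$, with centroid $c_P$, choose independently a random frame $f(P)$. Its base point is uniform on $A_L$, and it is uniform among the frames at that point. The process
\[
\Xi:=\bigcup_P\,P\cap\bigl(c_P+\Psi_{f(P)}^{-1}(X)\bigr)
\]
is stationary.

For fixed $u$, the map $f\mapsto f_u$ preserves the uniform measure on frames, by Liouville's theorem for the frame flow. Consequently, for each $x\in A_L$ and each $\Theta(f,u)\ge0$ supported in $|u|\le2D$,
\begin{equation}\label{liou}
\Ex\,\Theta\bigl(f,\Psi_f^{-1}(x)\bigr)=\frac1N\int\Ex'\bigl[\Theta(f,u)\det S(f,u)\bigr]\,du .
\end{equation}
On the left, charts that miss $x$ contribute zero. On the right, $\Ex'$ is the mean over a uniform frame $f'$ at $x$, and $f$ is determined by $f_u=f'$. To check \eqref{liou} for continuous $\Theta$, integrate both sides against a test function of $x$ and substitute $x=\Psi_f(u)$ on the left; both sides are continuous in $x$.

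Sum \eqref{liou} over the $N$ points of $X$ and use \eqref{strain}. Given the hyperplanes, $\Xi$ has intensity $1+O(\eps^q)$ on the small cells. So its intensity is $\varrho=1+O(\eps^q)$. Put $\lambda':=\lambda\varrho^{1/d}$. The dilated process $\varrho^{1/d}\Xi$ has intensity one, and therefore
\begin{equation}\label{dilate}
W_{\lambda'}(\Xi)\ge\varrho^{1+s/d}W(\lambda)\ge W(\lambda)-\Delta .
\end{equation}

By independence and \eqref{frullani}, the pairs in different cells contribute at most $b(2\lambda)-b(\lambda)+C\eps^q$ to $W_{\lambda'}(\Xi)$. By \eqref{liou} and stationarity, the pairs in a common cell contribute at most
\[
\frac{1+C\eps^q}N\sum_{\substack{x\ne y\in X\\|x-y|\le2D}}\Ex\bigl[\,Y_{\lambda'}(|x_1|);\ P\text{ small},\ x_1\in P\,\bigr].
\]
In this expression $P$ is the cell of the origin and $u=-c_P$. The frame $f'=f_u$ is uniform at $x$ and independent of the hyperplanes, and $x_1=\Psi_f^{-1}(y)-u$.

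Let $t=|x-y|$ and $x_0=(f')^{-1}\exp_x^{-1}y$. Then $x_0$ has a uniform direction and length $t(1+O(\eps t/D))$. By \eqref{geo}, $x_1=S^{-1}x_0+O(\eps t^2/D)$. The hypotheses of Lemma~\ref{pair} therefore hold at the origin. For $q=1$ this is immediate. In the other cases $S$ depends only on $P$, and we use \eqref{strain}. Since also $e^{-\lambda'|x_1|}\le\min(1,e^{-\lambda t}+C\eps\lambda t)$, each expectation above is at most $Y_{2\lambda}(t)+C\eta(t)$.

Because $X$ is separated, the measure $N^{-1}\sum_{x\ne y\in X}\delta_{x-y}$ satisfies \eqref{growth}. So \eqref{err} and \eqref{dilate} give
\[
\frac1N\sum_{x\ne y\in X}Y_{2\lambda}(|x-y|)\ge W(\lambda)+b(\lambda)-b(2\lambda)-\Delta .
\]
Adding the lower bound of Lemma~\ref{long} for $k_{2\lambda}$ proves (ii).
\end{proof}

\section{The second term}\label{sec:second}

The set $Z$ in Proposition~\ref{compare} has a random number of points. The next lemma lets us pass to a prescribed number.

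\begin{lemma}\label{glue}
Let $d\le s<d+1$. If $n_1\le N\le n_2$ and $n_2/n_1\to1$ as $N\to\infty$, then
\[
\En_s(A,N)+\En_s(A,n_1+n_2-N)\le\En_s(A,n_1)+\En_s(A,n_2)+o(N^2).
\]
\end{lemma}

\begin{proof}
Let $X_1$ and $X_2$ be optimal sets of $n_1$ and $n_2$ points. They have separation at least $cN^{-1/d}$ and satisfy \eqref{equi}. Cover $A$ by finitely many balls $B(z_i,r_0)$, with $z_i\in A$ and $r_0$ small. For radii $0\le r_i\le r_0$, let
\[
H:=\bigcup_iB(z_i,r_i),\qquad\Sigma:=\bigcup_i\{x:|x-z_i|=r_i\}.
\]
By smoothness, the $u$-neighborhood of $\Sigma$ has $\sigma$-measure at most $Cu$, uniformly in the radii. For $u\ge N^{-1/d}$ it therefore contains at most $CNu$ points of $X_1\cup X_2$.

Increase the radii from $0$ to $r_0$, one after another. The number $\#(X_1\setminus H)+\#(X_2\cap H)$ passes from $n_1$ to $n_2$ by jumps of size $O(N^{1-1/d})$. Fix $H$ so that it equals $N+O(N^{1-1/d})$. Let $X_j'$ be $X_j$ without its points within $N^{-1/d}$ of $\Sigma$, and put
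\[
Z_1:=(X_1'\setminus H)\cup(X_2'\cap H),\qquad Z_2:=(X_2'\setminus H)\cup(X_1'\cap H).
\]
Let $J_{jk}$ be the sum of $|x-y|^{-s}$ over $x\in X_j'\cap H$ and $y\in X_k'\setminus H$. Then
\[
E_s(Z_1)+E_s(Z_2)\le E_s(X_1)+E_s(X_2)+2(J_{12}+J_{21}-J_{11}-J_{22}).
\]

We claim that the last term is $o(N^2)$. Every pair in $J_{jk}$ has $|x-y|\ge N^{-1/d}$. If $u\le|x-y|<2u$, then $x$ is within $2u$ of $\Sigma$, so there are at most $CNu\cdot Nu^d$ such pairs. Hence the pairs with $|x-y|<u_0$ contribute at most $CN^2u_0^{1-\alpha}$. Pass to a subsequence along which the radii converge. By \eqref{equi}, the counting measures of $X_j'\cap H$ and $X_k'\setminus H$, divided by $N$, then have limits that do not depend on $j$ or $k$. So with the continuous kernel $\max(|x-y|,u_0)^{-s}$ the four sums agree up to $o(N^2)$. Letting $u_0\to0$ proves the claim.

Finally, delete or insert $O(N^{1-1/d})$ points to give $Z_1$ and $Z_2$ the required cardinalities. By Lemma~\ref{basic}(ii), this costs $O(N^{1-1/d+s/d}\log N)=o(N^2)$.
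\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
In each case of the theorem we have $\alpha<2q/(2q+1)$, on choosing $q$ large if $A$ is flat. For real $t$, with $t>0$ if $\alpha>0$, define
\[
F_t(N):=NL^s\bigl(t+h(L)\bigr),\qquad L=(N/\Hd(A))^{1/d},
\]
as a function of real $N>0$, and put $F_t(0)=0$. This is the main part of \eqref{two1} or \eqref{two2}, with $t$ in place of $C_d^*$ or $C_{s,d}$. Let $Q(N):=N^{\alpha/d}$ if $\alpha>0$, and $Q(N):=\log N$ if $\alpha=0$. Then $F_t''/Q$ has a positive limit at infinity. By Taylor's formula, the function
\[
G_N(n):=F_t(n)-F_t(N)-F_t'(N)(n-N)
\]
satisfies, for large $N$,
\begin{equation}\label{convex}
\begin{aligned}
G_N(n)&\ge cQ(N)(n-N)^2&&(n\ge0),\\
G_N(n)&\le CQ(N)(n-N)^2&&(N/2\le n\le2N).
\end{aligned}
\end{equation}
Let $n=\#Z$, with $Z$ from Proposition~\ref{compare}(i). Since $F_t'(N)=O(L^s\log L)$, rescaling gives
\begin{equation}\label{grand}
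\Ex\bigl[\En_s(A,n)-F_t(n)+G_N(n)\bigr]\le NL^s\bigl(e(\lambda)-t+\Delta\bigr).
\end{equation}

\smallskip
{\it Step 1: the constant.} Let
\[
t_*:=\liminf_{N\to\infty}\bigl(\En_s(A_L,N)/N-h(L)\bigr).
\]
If $\alpha>0$, then $t_*=C_{s,d}$ by Theorem~\ref{known1}. Keep $\lambda$ fixed and let $N\to\infty$, so that $\Delta\to C\lambda$. Proposition~\ref{compare}(ii) gives $t_*\ge e(\lambda)-C\lambda$. If $t<t_*$, then $\En_s(A,n)-F_t(n)$ is bounded below in $n$, and \eqref{convex} and \eqref{grand} give $t\le e(\lambda)+C\lambda$. Here $C$ does not depend on $t$. Hence
\begin{equation}\label{rate}
|e(\lambda)-t_*|\le C\lambda\qquad(0<\lambda\le\tfrac12).
\end{equation}
Thus $t_*=\lim_{\lambda\to0}e(\lambda)$ is finite and independent of $A$. For $s=d$ we define $C_d^*:=t_*$.

\smallskip
{\it Step 2: the lower bound.} Now take $t=t_*$ and $\lambda=L^{-2q/(2q+1)}$. Then $\eps^q=\lambda\log^{4q}L$, so $\Delta=o(L^{-\alpha})$. Write
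\[
\mathcal R(n):=\En_s(A,n)-F_{t_*}(n).
\]
Since $NL^{s-\alpha}=N^2/\Hd(A)$, Proposition~\ref{compare}(ii) and \eqref{rate} give
\begin{equation}\label{low}
\mathcal R(N)\ge-o(N^2).
\end{equation}

\smallskip
{\it Step 3: the upper bound.} By \eqref{grand} and \eqref{rate}, for each $N$ there is an integer $n=n(N)$ with $\mathcal R(n)+G_N(n)\le o(N^2)$. By \eqref{low}, $\mathcal R(n)\ge-o(N^2)-(n-N)^2$ uniformly in $n\ge0$. Since $Q(N)\to\infty$, it follows from \eqref{convex} that
\[
|n(N)-N|=o\bigl(NQ(N)^{-1/2}\bigr),\qquad\mathcal R(n(N))\le o(N^2).
\]
Fix $u>0$ and apply this at the integers nearest to $N(1\pm uQ(N)^{-1/2})$. For large $N$ we obtain $n_1<N<n_2$ with
\[
|n_j-N|\le2uNQ(N)^{-1/2},\qquad\mathcal R(n_j)\le o(N^2).
\]
Let $N':=n_1+n_2-N$. Lemma~\ref{glue} and \eqref{convex} give
\[
\mathcal R(N)+\mathcal R(N')\le G_N(n_1)+G_N(n_2)-G_N(N')+o(N^2)\le Cu^2N^2+o(N^2).
\]
By \eqref{low} applied at $N'$, we have $\limsup\mathcal R(N)/N^2\le Cu^2$. Since $u$ is arbitrary, $\mathcal R(N)=o(N^2)$.
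\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $s=d$, and let $\Xi$ be stationary of intensity one. By the ergodic theorem, $\#(\Xi\cap B(0,R))/(\beta R^d)$ converges almost surely to a random density $\varrho$ with $\Ex\varrho=1$. The kernel $Y_\lambda$ is a completely monotone function of squared distance. So universal optimality, scaling and Fatou's lemma give $W_\lambda(\Xi)\ge\Ex\,\varphi(\varrho)$, where $\varphi(0)=0$ and
\[
\varphi(\varrho):=\varrho^2\sum_{0\ne v\in\Lambda}|v|^{-d}\exp\bigl(-\lambda|v|\varrho^{-1/d}\bigr).
\]
Each term has an increasing derivative, so $\varphi$ is convex and $W_\lambda(\Xi)\ge\varphi(1)$. A random translate of $\Lambda$ gives equality. Hence $W(\lambda)=\varphi(1)$.

The ball of radius $R$ contains $\beta R^d+O(R^{d-1})$ lattice points. Thus, for some constant $B$,
\[
\mathcal S(R):=\sum_{\substack{v\in\Lambda\\0<|v|\le R}}|v|^{-d}=d\beta\log R+B+o(1).
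\]
As $\lambda\to0$,
\[
W(\lambda)=\int_0^\infty e^{-u}\mathcal S(u/\lambda)\,du=-d\beta(\log\lambda+\gamma)+B+o(1),
\]
and so $C_d^*=B$. Likewise, as $u\to0^+$,
\[
\zeta_\Lambda(d+u)=u\int_0^\infty R^{-u-1}\mathcal S(R)\,dR=\frac{d\beta}u+B+o(1).
\]
This proves the first assertion.

For the hexagonal lattice of covolume one, the Kronecker limit formula and the Chowla--Selberg formula give the classical value
\[
B=\pi\Bigl(2\gamma+\log(\sqrt3\,\pi)-3\log\frac{\Gamma(1/3)}{\Gamma(2/3)}\Bigr);
\]
compare \cite{St}. On $S^2$ we have $\sigma(B(x,r))=\pi r^2$ for $r\le2$, so $V_2(S^2)=\frac12\log2$. Substituting these values in \eqref{two1} completes the proof.
\end{proof}

\end{document}
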